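\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathcal A}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G_p}
\newcommand{\W}{\mathbf W}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}\ }

\title{Maximal and large solutions of $\Delta_pu=u^q$ in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $p>1$, $q>p-1$ and let $F\subset\R^N$ be closed. We show that the maximal solution of $-\Delta_pu+u^q=0$ outside $F$ is comparable to a potential of $F$ built from the Bessel capacity $C_{p,q/(q-p+1)}$. Measurable coefficients are allowed. This gives the exact Wiener test for boundary blow up and the exact class of removable sets. We also characterize the open sets that have exactly one large solution. For the Laplacian, this replaces the sufficient condition of Marcus and V\'eron by a necessary and sufficient one.
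\end{abstract}

\section*{Version fran\c caise abr\'eg\'ee}
Soient $p>1$, $q>p-1$, $s=q/(q-p+1)$ et $F\subsetneq\R^N$ un ferm\'e. La solution maximale de $-\Delta_pu+u^q=0$ hors de $F$ est comparable au potentiel $W_F$ d\'efini en \eqref{WF}. Une grande solution existe donc exactement lorsque $W_F=\infty$ sur $\partial F$, et les compacts \'eliminables sont ceux de capacit\'e $C_{p,s}$ nulle. Lorsqu'elle existe, la grande solution est unique si et seulement si $C_{1,p}(F\cap G)=0$ entra\^ine $C_{p,s}(F\cap G)=0$ pour tout $C_{p,s}$-quasi-ouvert $G$.

\section{Introduction}
This paper is concerned with nonnegative solutions of
\begin{equation}\label{eq}
\LL u+u^q=0,\qquad \LL u:=-\operatorname{div}\A(x,\nabla u),
\end{equation}
in $D=\R^N\setminus F$, where $F\subsetneq\R^N$ is closed, $N\ge2$, $p>1$ and $q>p-1$. The field $\A$ is measurable in $x$, satisfies $\A(x,t\xi)=|t|^{p-2}t\A(x,\xi)$ for $t\ne0$, and for $\xi\ne\xi'$
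\begin{equation}\label{A}
\begin{aligned}
(\A(x,\xi)-\A(x,\xi'))\cdot(\xi-\xi')&\ge\Lambda^{-1}(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|^2,\\
|\A(x,\xi)-\A(x,\xi')|&\le\Lambda(|\xi|+|\xi'|)^{p-2}|\xi-\xi'|.
\end{aligned}
\end{equation}
The examples to keep in mind are $-\Delta_p$ and linear uniformly elliptic operators with bounded measurable coefficients. Equation \eqref{eq} has a maximal solution $U_F$ in $D$. A solution is \emph{large} if it tends to $\infty$ at each point of $\partial D$.

We address two questions: (a) how big is $U_F$, and where does it blow up; (b) for which $D$ is the large solution unique.

For $\LL=-\Delta$ and $N\ge3$ the answer to (a) is known. The delicate range is $q\ge N/(N-2)$. Dhersin and Le Gall \cite{DL} treated $q=2$ by means of the Brownian snake. Labutin \cite{La} characterized, for all $q$, the domains that carry a large solution. Marcus and V\'eron \cite{MV2,MV3} proved that $U_F$ is comparable to a $C_{2,q'}$-capacitary potential of $F$, and obtained the pointwise Wiener test. These results quantify the theorem of Baras and Pierre \cite{BP} that the removable sets are the $C_{2,q'}$-null sets. The analytic proofs move the Laplacian onto a test function and add up solutions. Neither operation is available for $p\ne2$.

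For $\LL=-\Delta_p$, $1<p<N$, the expected capacity is $C_{p,s}$ with $s=q/(q-p+1)$. Bidaut-V\'eron, Nguyen and V\'eron \cite{BNV} solved the equation with any measure datum that vanishes on $C_{p,s}$-null sets. The necessary condition of Bidaut-V\'eron \cite{BV} has $s+\e$ in place of $s$. Nguyen and V\'eron \cite{NV} showed that a large solution exists if a Wiener test holds for the capacity attached to a larger exponent $q_1>Nq/p$. We know of no sharp result on (a) for $p\ne2$.

On (b), sufficient conditions are known for the Laplacian; see \cite{MV1,Ve,MV2,MV3}, and \cite{LMV,Ki} for other nonlinearities. For irregular domains they rely on a convexity argument from \cite{MV1}, which needs a linear operator.

Here we answer (a) for all $p>1$ and $q>p-1$, and we extend the Baras--Pierre theorem with the exact capacity. We then show that a solution comparable to $U_F$ is equal to $U_F$. With this we answer (b) by a condition that is both necessary and sufficient. To our knowledge the last result is new even for the Laplacian.

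\section{Statement of main results}
Write $C_{\alpha,t}$ for Bessel capacity, $t'=t/(t-1)$, and
\[
s=\frac q{q-p+1},\qquad s'=\frac q{p-1},\qquad \beta=\frac p{q-p+1}.
\]
The \emph{capacitary potential} of $F$ is
\begin{equation}\label{WF}
W_F(x)=\sum_{m\in\Z}2^{m\beta}a_m(x)^{\frac1{p-1}},\qquad
a_m(x)=C_{p,s}\big(2^m(F\cap\bar B_{2^{-m}}(x))\big).
\end{equation}
For $p=2$ this is the potential of \cite{MV2}, in its equivalent form with balls in place of annuli. For a continuous function $u$ on $D$ and $x\in\R^N$ put
\[
u_*(x)=\lim_{r\to0}\ \inf_{D\cap B_r(x)}u .
\]
Thus $u_*=u$ in $D$, and $u_*$ is the lower limit of $u$ on $\partial D$.

\begin{theorem}\label{t:est}
There is $C=C(N,p,q,\Lambda)$ such that
\[
C^{-1}W_F(x)\le (U_F)_*(x)\le C\,W_F(x)\qquad\forall x\in\bar D .
\]
The upper bound holds for every nonnegative continuous subsolution of \eqref{eq} in $D$.
\end{theorem}

For $\LL=-\Delta$, $q\ge N/(N-2)$ and $x\in D$ this is the main theorem of \cite{MV2}.

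\begin{theorem}\label{t:wiener}
Let $y\in\partial D$. Then $U_F(x)\to\infty$ as $x\to y$ if and only if $W_F(y)=\infty$. This holds at all $y\in\partial D$ outside a $C_{p,s}$-null set. A large solution exists if and only if it holds at every $y\in\partial D$.
\end{theorem}

When $ps<N$, the scaling of $C_{p,s}$ turns the condition $W_F(y)=\infty$ into
\[
\int_0^1\Big(\frac{C_{p,s}(F\cap B_r(y))}{r^{N-p}}\Big)^{\frac1{p-1}}\frac{dr}r=\infty .
\]
So the test of \cite{NV} is valid with $q_1=q$, and it is then also necessary.

\begin{theorem}\label{t:rem}
\emph{(i)} A compact set $K$ satisfies $C_{p,s}(K)=0$ if and only if, for every open $\Omega\supset K$, every solution of $\LL u+|u|^{q-1}u=0$ in $\Omega\setminus K$ extends to a solution in $\Omega$.

\emph{(ii)} Let $p\le N$ and let $\mu$ be a finite signed measure on a bounded open set $\Omega$. If $\LL u+|u|^{q-1}u=\mu$ has a renormalized solution vanishing on $\partial\Omega$, then $|\mu|$ vanishes on Borel $C_{p,s}$-null sets.
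\end{theorem}

For $\LL=-\Delta_p$ and $p<N$ the converse of (ii) is \cite[Theorem 1.1]{BNV}, so the admissible data are now characterized. The next result takes the place of the convexity argument of \cite{MV1}.

\begin{theorem}\label{t:rigid}
If $u$ solves \eqref{eq} in $D$ and $u\ge cU_F$ for some $c>0$, then $u=U_F$.
\end{theorem}

A set $G$ is \emph{quasi-open} if there are open sets $O$ with $C_{p,s}(O)$ arbitrarily small such that $G\cup O$ is open. A set is \emph{polar} if its $C_{1,p}$-capacity is zero.

\begin{theorem}\label{t:uniq}
Let $D$ be an open set, bounded or not, in which \eqref{eq} has a large solution. The large solution is unique if and only if
\begin{equation}\label{U}
C_{1,p}(F\cap G)=0\ \Longrightarrow\ C_{p,s}(F\cap G)=0\qquad\text{for every quasi-open set }G.
\end{equation}
\end{theorem}

If $ps>N$, quasi-open sets are open, and \eqref{U} says that no nonempty relatively open subset of $F$ is polar. If $ps\le N$, quasi-open and $C_{p,s}$-finely open sets agree up to null sets \cite[\S6.4]{AH}, so either class may be used in \eqref{U}.

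The hypothesis of \cite{MV2} is that $F$ coincides, up to a null set, with the fine closure of its fine interior $F_0$. It implies \eqref{U}. Indeed, if $G$ is finely open and $F\cap G$ is polar, then $F_0\cap G$ is finely open and of measure zero, hence empty, and $G$ misses the fine closure of $F_0$.

For an example, remove from a ball a compact smooth submanifold of dimension $d$, with $N-ps<d<N$. Large solutions exist, and the hypothesis of \cite{MV2} fails. By Theorem \ref{t:uniq}, uniqueness holds exactly when $d>N-p$. In particular the Wiener test alone does not imply uniqueness.

\section{Proofs}
Constants $c,C>0$ depend only on $N,p,q,\Lambda$ unless stated otherwise. We omit $x$ from $\A(x,\xi)$. Measures are nonnegative except in Theorem \ref{t:rem}, and $\|\mu\|$ is the total mass.

Solutions are continuous weak solutions in $W^{1,p}_{\rm loc}$. We use the comparison principle and the standard local theory \cite{Se,MZ}: the Caccioppoli, local boundedness and Harnack inequalities, and the compactness of locally bounded families of solutions. If $u$ is a subsolution and $l\ge0$, so is $(u-l)_+$. The scaling $u\mapsto r^\beta u(x_0+r\,\cdot)$ preserves our class of equations.

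\step{Capacities.} The facts quoted here are in \cite[Chapters 2, 4, 6]{AH}. Put
\[
I^r\mu(x)=\int_0^r\frac{\mu(B_t(x))}{t^{N-p}}\frac{dt}t,\qquad I=I^1,\qquad
\cp(E)=\inf\{\|f\|_s^s:\ f\ge0,\ If\ge1\text{ on }E\}.
\]
The kernel of $I$ is at most $C\G$, where $\G$ is the Bessel kernel. In turn $\G$ is bounded by a summable combination of translates of that kernel. Hence $\cp\approx C_{p,s}$ and $\|I\mu\|_{s'}\approx\|\G*\mu\|_{s'}$. The abbreviation q.e.\ refers to this capacity. For $f\in L^s$, $If$ is finite q.e.\ and quasi-continuous. We have $\cp(2E)\approx\cp(E)$, and $\cp(rE)\le r^{N-ps}\cp(E)$ for $r\le1$. The Kellogg property therefore gives
\begin{equation}\label{kellogg}
\sum_{m\ge0}a_m(y)^{s'-1}=\infty\qquad\text{for q.e. }y\in F .
\end{equation}
For $ps>N$ this is trivial, since points have positive capacity.

Call a finite measure \emph{$r$-admissible} if $\int(I^r\mu)^{s'}dx\le\|\mu\|$. This property survives mollification and decreasing $r$. By rescaling the capacitary measure, every compact set $K$ carries an $r$-admissible measure of mass $r^{N-ps}\cp(K/r)$.

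A Borel set is nonpolar if and only if it carries a nonzero measure in $W^{-1,p'}$. By Wolff's inequality, a finite measure $\mu$ belongs to $W^{-1,p'}$ if and only if $\int\W\mu\,d\mu<\infty$, where
\[
\W\mu(x)=\sum_{i\ge0}\big(2^{i(N-p)}\mu(B_{2^{-i}}(x))\big)^{\frac1{p-1}}.
\]
The restriction $\nu$ of such a measure to $\{\W\mu\le n\}$ satisfies $\nu(B_t(x))\le C_\nu t^{N-p}$ for $t\le1$. Interpolating between $L^1$ and $L^\infty$ gives $\|t^{p-N}\nu(B_t(\cdot))\|_{s'}\le C_\nu t^{p/s'}$. Therefore
\begin{equation}\label{nonpolar}
\text{a nonpolar Borel set carries a probability measure $\nu\in W^{-1,p'}$ with $I\nu\in L^{s'}$.}
\end{equation}
In particular $C_{p,s}$-null sets are polar.

\step{Test functions.} Let $\chi=N/(N-1)$. Fix $\tau>0$ so small that $\gamma:=(p-1)(1+\tau)<\min\{q,(p-1)\chi\}$ and that $I:L^s\to L^{s(1+\theta)}$ is bounded for $\theta:=\tau q/(q-\gamma)$. This is possible because the kernel of $I$ lies in $L^1\cap L^t$ for some $t>1$. Put $k=pq/(q-\gamma)$ and $\kappa=(p-1)(1+\theta)$. By Young's inequality,
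\begin{equation}\label{young}
\psi^{k-p}v^\gamma y\le\delta\psi^kv^q+C_\delta\,y^{q/(q-\gamma)}\qquad(\psi,v,y\ge0,\ \delta>0).
\end{equation}

A \emph{family} is a finite collection of pairs $(\phi_i,\lambda_i)$, with $\phi_i\ge0$ Lipschitz and $\lambda_i>0$ constant. Given a family and a Sobolev function $v\ge0$, set
\begin{gather*}
\eta=\sum\phi_i^p,\qquad\psi=(1-\eta)_+,\qquad g=\sum\phi_i^{p-1}|\nabla\phi_i|,\qquad
\Theta=\sum\phi_i^p\Big(1+\frac v{\lambda_i}\Big)^{-\tau},\\
\omega=\sum\phi_i^p\frac\tau{\lambda_i}\Big(1+\frac v{\lambda_i}\Big)^{-1-\tau},\qquad
R=\sum|\nabla\phi_i|^p\lambda_i^{p-1}\Big(1+\frac v{\lambda_i}\Big)^{\gamma}.
\end{gather*}
Then
\begin{equation}\label{rel}
|\nabla\eta|\le pg,\qquad|\nabla\Theta+\omega\nabla v|\le pg,\qquad v\omega\le\tau\Theta\le\tau\eta,\qquad g^p\le C\omega^{p-1}R,
\end{equation}
the last by H\"older's inequality. Each piece $\phi_i$ of the cutoff has its own height $\lambda_i$, and this is what avoids a loss in the exponent $s$.

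\begin{lemma}\label{l:test}
Let $\psi$ have compact support, and let $v\ge0$ belong to $W^{1,p}\cap L^\infty$ near $\supp\psi$. Suppose that $\sigma\ge0$ and $\int(\A(\nabla v)\cdot\nabla\varphi+v^q\varphi)\le\sigma\|\varphi\|_\infty$ for all $0\le\varphi\in W^{1,p}\cap L^\infty$ vanishing outside $\supp\psi$. Then
\[
\int\psi^kv^q+\int\psi^k\omega|\nabla v|^p+\sup_{t>0}\frac1t\int_{\{v<t\}}\psi^k|\nabla v|^p\le C\Big(\sigma+\int\psi^{k-p}R\Big).
\]
\end{lemma}

\begin{proof}
Take $\varphi=\psi^ke^{-\Theta}$, so that $e^{-1}\psi^k\le\varphi\le\psi^k$. By \eqref{rel}, $|\nabla\varphi-\varphi\omega\nabla v|\le C\psi^{k-1}g$ and
\begin{equation}\label{cross}
|\nabla v|^{p-1}\psi^{k-1}g\le C(\psi^k\omega|\nabla v|^p)^{1/p'}(\psi^{k-p}R)^{1/p}.
\end{equation}
Testing with $\varphi$ and using Young's inequality bounds the first two terms. It then bounds $\int|\nabla v|^{p-1}|\nabla\varphi|$ as well. Testing with $\varphi\min(v,t)/t$ bounds the third term.
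\end{proof}

Our families come from distances to level sets, in the spirit of Netrusov's description of capacities (see \cite[Chapter 4]{AH}). For a Borel function $h:\R^N\to[0,\infty]$ and $n\in\Z$ let
\[
\phi_n(x)=2^{n/\beta}\min\{1,\dist(x,\{h\le2^n\})\},\qquad\lambda_n=2^n,\qquad Jh=\sum_{n\in\Z}\phi_n^p .
\]
A finite set of these pairs is called an \emph{$h$-family}.

\begin{lemma}\label{l:h}
\emph{(i)} $Jh(x)\approx\int_0^1r^{p-1}(\inf_{B_r(x)}h)^{p/\beta}dr\le CI(h^{p/\beta})(x)$.

\emph{(ii)} For every $h$-family, $\eta+\sum|\nabla\phi_n|^p\le Ch^{p/\beta}$ and $R\le C(h^q+v^\gamma h^{q-\gamma})$.

\emph{(iii)} If $b>0$ and $\cp(E)\le b$, there is $h$ with $Jh>1$ on $E$ and $\int h^q\le Cb$.

\emph{(iv)} If $Jh>1$ on a compact set, then $\eta>1$ on that set for some $h$-family.
\end{lemma}

\begin{proof}
For (i), sum the identities $\phi_n(x)^p=2^{np/\beta}\int_0^1pr^{p-1}\mathbf 1[h>2^n\text{ on }B_r(x)]\,dr$. For (ii), note that $\phi_n$ and $|\nabla\phi_n|$ are at most $2^{n/\beta}\mathbf 1_{\{h>2^n\}}$ a.e., and sum geometric series, using $p/\beta=q-p+1$ and $\gamma<q$.

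For (iii), take $f\ge0$ with $If\ge1$ on $E$ and $\|f\|_s^s\le2b$. The mean of $f$ over a ball is at most the infimum on that ball of the uncentered maximal function $\mathcal Mf$. So $h=C(\mathcal Mf)^{\beta/p}$ works, by (i), the maximal theorem and $q\beta/p=s$. Part (iv) follows from compactness, since the $\phi_n$ are continuous.
\end{proof}

\subsection*{Proof of Theorem \ref{t:est}}
The upper bound comes from raising the level of truncation from one scale to the next, as in Kilpel\"ainen and Mal\'y \cite{KM}. The following lemma is one step.

\begin{lemma}\label{l:step}
There is $A=A(N,p,q,\Lambda)$ with the following property. Let $K\subset S\subset\bar B_1$, with $K$ compact and $S$ measurable, and let $v\ge0$ be a continuous subsolution in $B_1\setminus K$. Suppose that $0<b\le d$ and
\[
\cp(K)\le b^{p-1},\qquad|S|\le d^\kappa,\qquad\int_{B_1\setminus S}v^\gamma\le d^\gamma .
\]
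Then there is $S'\supset K$ with $|S'|\le Cb^\kappa$ and $\int_{B_{1/2}\setminus S'}(v-Ad)_+^\gamma\le2^{-N}(d/2)^\gamma$.
\end{lemma}

\begin{proof}
Choose $h$ with $\int h^q\le Cb^{p-1}$ and an $h$-family whose sum $\eta_1$ exceeds $1$ on $K$. Add the pair $((4|x|-2)_+,d)$. Then $\supp\psi\subset\bar B_{3/4}\setminus K$ and
\[
R\le C\big(h^q+v^\gamma h^{q-\gamma}+d^{p-1}+v^\gamma d^{-\tau(p-1)}\big).
\]
The integral of the last term over $B_1\setminus S$ is at most $d^{p-1}$. Apply \eqref{young} with $y=h^{q-\gamma}+d^{-\tau(p-1)}\mathbf 1_S$, for which
$\int y^{q/(q-\gamma)}\le C(b^{p-1}+|S|d^{-\theta(p-1)})\le Cd^{p-1}$.
Lemma \ref{l:test} with $\sigma=0$ gives
\begin{equation}\label{energy}
\int\psi^kv^q+\sup_{t>0}\frac1t\int_{\{v<t\}}\psi^k|\nabla v|^p\le Cd^{p-1}.
\end{equation}

Let $S'=\{\eta_1>1/4\}$. By Lemma \ref{l:h}(i) and the choice of $\theta$, $|S'|\le C(\int h^q)^{1+\theta}\le Cb^\kappa$. Let $\zeta=\min\{1,(2-4\eta_1)_+\}$ and $E=B_{1/2}\cap\{\zeta>0\}$. On $E$ we have $\psi\ge1/2$ and
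$|\nabla\zeta|^p\le C\eta_1^{p-1}\sum|\nabla\phi_n|^p\le Ch^{q-p+1}$. Moreover
\[
\int_Ev^{p-1}(1+h^{q-p+1})\le\int_{B_1\setminus S}v^{p-1}+|S|+2\int_Ev^q+\int h^q\le Cd^{p-1},
\]
because $|S|\le\min\{|B_1|,d^\kappa\}\le Cd^{p-1}$. With \eqref{energy} and $\min(v,t)^p\le tv^{p-1}$ this yields
\[
\|\zeta\min(v,t)\|^p_{W^{1,p}(B_{1/2})}\le Ctd^{p-1}.
\]
The embedding $W^{1,p}\subset L^{p\chi}$ gives $|\{v>t\}\cap B_{1/2}\setminus S'|\le C(d/t)^{(p-1)\chi}$. Hence the integral in the statement is at most $CA^{\gamma-(p-1)\chi}d^\gamma$, and it suffices to take $A$ large.
\end{proof}

\step{The upper bound.} Let $u\ge0$ be a continuous subsolution in $D$. We may take $x=0$ and $W_F(0)<\infty$. For $j\ge0$ let $K_j=2^j(F\cap\bar B_{2^{-j}})$ and $b_j=\cp(K_j)^{1/(p-1)}+2^{-j(\beta+1)}$. With $C_0$ large, define
\begin{gather*}
d_0=C_0+b_0,\qquad d_{j+1}=2^{-\beta-1}d_j+C_0b_j+b_{j+1},\\
l_0=0,\qquad l_{j+1}=l_j+A2^{j\beta}d_j,\qquad v_j(y)=2^{-j\beta}(u(2^{-j}y)-l_j)_+ .
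\end{gather*}
Then $v_{j+1}(y)=2^{-\beta}(v_j(y/2)-Ad_j)_+$. The hypotheses of Lemma \ref{l:step} hold for $j=0$ with $S_0=\bar B_1$. If they hold for $(v_j,K_j,S_j,b_j,d_j)$, the lemma shows that they hold at rank $j+1$ with $S_{j+1}=2S'\cap\bar B_1$.

The recursion gives $\sum2^{j\beta}d_j\le C(1+W_F(0))$. In particular $|S_j|\to0$, so $\inf_{B_1\setminus S_j}v_j\le Cd_j$ for large $j$. Thus
\[
u_*(0)\le\lim_{j\to\infty}(l_j+C2^{j\beta}d_j)\le C(1+W_F(0)).
\]
By scaling, $u_*(0)\le C(2^{j\beta}+W_F(0))$ for every $j\in\Z$. Let $j\to-\infty$.

Since $a_m\le C$, we recover the Keller--Osserman bound $u\le C\dist(\cdot,F)^{-\beta}$. It yields $U_F$ in the usual way, as the decreasing limit of large solutions in smooth bounded open sets exhausting $D$.

\medskip
For the lower bound we use capacitary measures as data, as in \cite{La,MV2,NV}, but one scale at a time.

\begin{lemma}\label{l:gain}
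Let $m\ge0$ and let $\mu\in W^{-1,p'}$ be $r$-admissible and supported in $\bar B_{2r}(x)$. Let $w\ge0$ be the variational solution of $\LL w+w^q=\mu$ in $B_{8r}(x)$ with boundary value $m$. Then
\[
w\ge m+c\,(r^{p-N}\|\mu\|)^{\frac1{p-1}}-Cr^{p'}m^{s'}\qquad\text{a.e. in }B_{4r}(x).
\]
\end{lemma}

\begin{proof}
By scaling take $x=0$ and $r=1$, and write $\|\mu\|=b^{p-1}$. Since $\|\mu\|\le C\|I\mu\|_{s'}$, admissibility gives $b\le C$. By comparison we may replace the datum by $\e^{p-1}\mu$, with $\e\in(0,1)$ to be fixed.

Let $z\in W_0^{1,p}(B_8)$ solve $\LL z=\mu$. Then $\int z^q\le Cb^{p-1}$. For $p<N$ this follows from the estimates \cite[Theorem 2.1]{PV} and \cite[Theorem 2.3]{BNV}, which read
\[
z\le C\widetilde\W\mu,\qquad\int(\widetilde\W\mu)^q\le C\int(\G*\mu)^{s'},\qquad
\widetilde\W\mu(y):=\int_0^{32}\Big(\frac{\mu(B_t(y))}{t^{N-p}}\Big)^{\frac1{p-1}}\frac{dt}t .
\]
For $p\ge N$, the bound $\int|\nabla\min(z,t)|^p\le Ct\|\mu\|$ and Sobolev's inequality give $\|z\|_q\le Cb$, which suffices. As $w\le m+\e z$, we get
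\[
\int w^q\le CE,\qquad E:=m^q+\e^qb^{p-1}.
\]

For $\rho\le8$, the solution $z_0\in W^{1,p}_0(B_\rho)$ of $\LL z_0=1$ satisfies $0\le z_0\le C_0$. For $t\ge0$, the function $t-t^{s'}z_0$ is a subsolution of $\LL u+|u|^{q-1}u=0$. Hence
\begin{equation}\label{barrier}
w\ge t\ \text{ on }\partial B_\rho\quad\Longrightarrow\quad w\ge t-C_0t^{s'}\ \text{ in }B_\rho .
\end{equation}
In particular $\tilde w=w-m+C_0m^{s'}\ge0$ in $B_8$. Outside $\bar B_2$ we have $\LL\tilde w=-w^q$, and local boundedness gives $w^q\le CE$ on $\{5/2<|y|<7\}$. Test the equation with a cutoff equal to $1$ on $B_4$ and supported in $B_5$. Then apply the Caccioppoli and Harnack inequalities to $\tilde w$ in the annulus. We obtain
\[
(\e b)^{p-1}\le CE+C\int_{B_5\setminus B_4}|\nabla w|^{p-1}\le CE+C\big(\min_{\partial B_4}\tilde w\big)^{p-1}.
\]
Since $q>p-1$, for small $\e$ this gives $w\ge t:=(m+c\e b-Cm^{s'})_+$ on $\partial B_4$. By \eqref{barrier},
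$w\ge m+c\e b-Cm^{s'}-C(\e b)^{s'}$ in $B_4$. As $b\le C$ and $s'>1$, the last term is absorbed when $\e$ is small.
\end{proof}

\begin{lemma}\label{l:lower}
Let $\mu_1,\mu_2,\dots$ be finite measures with compact support in $F$, and let $\varrho_n$ be mollifiers with radii tending to $0$. Let $u_n\in W^{1,p}_0(B_n)$ solve $\LL u_n+u_n^q=\varrho_n*(\mu_1+\dots+\mu_n)$. A subsequence converges locally uniformly in $D$ to a solution $u$ with the following property. Let $x\in\bar D$ and $j\in\Z$. For each $i\ge j$ let $\nu_i$ be $2^{-i}$-admissible, supported in $\bar B_{2^{-i}}(x)$, and dominated by one of the $\mu_l$. Then
\begin{equation}\label{sum}
\sum_{i\ge j}\big(2^{i(N-p)}\|\nu_i\|\big)^{\frac1{p-1}}\le C\big(u_*(x)+2^{-jp'}u_*(x)^{s'}\big).
\end{equation}
\end{lemma}

\begin{proof}
The Keller--Osserman bound gives the convergence. Fix $j'\ge j$ and let $m_i$ be the infimum of $u_n$ on $B_{2^{3-i}}(x)$. For large $n$ and $j\le i\le j'$, comparison and Lemma \ref{l:gain}, applied to $\varrho_n*\nu_i$, give
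\begin{equation}\label{rec}
m_{i+1}\ge m_i+c\big(2^{i(N-p)}\|\nu_i\|\big)^{\frac1{p-1}}-C2^{-ip'}m_i^{s'} .
\end{equation}
The $m_i$ increase with $i$. So the sum over $j\le i\le j'$ in \eqref{sum} is at most $C(u_n+2^{-jp'}u_n^{s'})$ at every point of $B_{2^{2-j'}}(x)$. Let $n\to\infty$ and then $j'\to\infty$.
\end{proof}

\step{The lower bound.} Given $x\in\bar D$, choose for each $i\in\Z$ a $2^{-i}$-admissible measure $\nu_i$ on $F\cap\bar B_{2^{-i}}(x)$ of mass $\approx2^{-i(N-ps)}a_i(x)$. Apply Lemma \ref{l:lower} to these measures. Since $ps-p=\beta(p-1)$, the terms in \eqref{sum} are comparable to those of $W_F(x)$. The terms of $W_F(x)$ with $i<j$ add up to at most $C2^{j\beta}$. Since $\beta s'-p'=\beta$, we conclude that $W_F(x)\le C2^{j\beta}$ whenever $2^{j\beta}\ge u_*(x)$. Hence $W_F(x)\le Cu_*(x)\le C(U_F)_*(x)$. \qed

\subsection*{Proof of Theorem \ref{t:wiener}}
The first assertion is contained in Theorem \ref{t:est}, and the last follows by maximality. If $W_F(y)<\infty$, then $a_m(y)$ decays geometrically as $m\to\infty$. By \eqref{kellogg}, such points of $F$ form a null set. \qed

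\subsection*{Proof of Theorem \ref{t:rem}}
(i) Let $\cp(K)=0$. Theorem \ref{t:est}, applied to the subsolutions $u^\pm$, gives $|u|\le CW_{K\cup\Omega^c}=CW_{\Omega^c}$. So $u$ is bounded near $K$. Since $K$ is polar, it is removable for bounded solutions \cite{Se}. Conversely, if $U_K$ extends to a solution in $\R^N$, then $U_K=0$ by the Keller--Osserman bound. Hence $W_K=0$ off $K$, and $\cp(K)=0$.

(ii) We use only the following properties of a renormalized solution \cite{DMOP}. First, $u\in L^q$, $|\nabla u|^{p-1}\in L^1$, and the equation holds in distributions. Second, the truncations $T_nu$ of $u$ at $\pm n$ lie in $W^{1,p}_0(\Omega)$, and $|\int\A(\nabla T_nu)\cdot\nabla\varphi|\le C\|\varphi\|_\infty$ for $\varphi\in W^{1,p}_0(\Omega)\cap L^\infty$, uniformly in $n$. In this proof $C$ may depend on $u$, $\mu$ and $\Omega$.

Let $v=(T_nu)^\pm$, extended by zero. Testing with $\varphi\min(1,v/\e)$ and letting $\e\to0$ shows that $v$ satisfies the hypothesis of Lemma \ref{l:test} with $\sigma$ independent of $n$.

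Let $K\subset\Omega$ be compact with $\cp(K)=0$. Take an $h$-family with $\eta>1$ on $K$ and $\|h\|_q\le1$. Add the pair $(\dist(\cdot,\Omega),1)$, which contributes nothing inside $\Omega$. Apply Lemma \ref{l:test} and let $n\to\infty$. This gives $\int_\Omega\psi^k\omega|\nabla u|^p\le C$, where now $v=|u|$. We may let $\|h\|_q\to0$. By \eqref{cross} and Lemma \ref{l:h}(ii),
\[
\int_\Omega|\nabla u|^{p-1}|\nabla\psi^k|\le C\Big(\int_\Omega R\Big)^{1/p}\to0,
\]
and $\psi\to1$ in measure in $\Omega$. Take $\zeta\in C_c^\infty(\Omega)$ with $0\le\zeta\le1$ and $\zeta=1$ on $K$, and test the equation with $\zeta(1-\psi^k)$. We get $\int\zeta(1-\psi^k)\,d\mu\to0$, so $|\mu(K)|\le|\mu|(\supp\zeta\setminus K)$. Shrinking $\supp\zeta$ gives $\mu(K)=0$. The Hahn decomposition and inner regularity finish the proof. \qed

\subsection*{Proof of Theorem \ref{t:rigid}}
We combine a Picone type inequality (compare \cite{DS}) with an exponential weight, as in weak maximum principles under volume growth \cite{PRS}. The weight is built from $U=U_F$ itself. For $x\in D$ let
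\[
\hat\phi_n(x)=\min\big\{1,\,2^{n/\beta}\dist(x,\{y\in D:U(y)\le2^n\})\big\},\qquad\Psi=\sum_{n\ge0}\hat\phi_n^p .
\]
Since $\hat\phi_n=0$ where $U\le2^n$, the sum is locally finite in $D$.

\begin{lemma}\label{l:weight}
There is $H=H(N,p,q,\Lambda)$ with the following property. For every compact $D'\subset D$ and $\delta>0$ there are a function $h$ and an $h$-family such that $h=0$ on $D'$, $\psi$ has compact support in $D$, and
\[
\int_Dh^qe^{-H\Psi-|x|}\,dx\le\delta .
\]
\end{lemma}

\begin{proof}
We use the known recursion for capacities on trees (see \cite{ARSW}), and prove what we need. Consider the tree of closed dyadic cubes $Q$ of side $\ell_Q\le1$ that meet $F$, and put $w_Q=\ell_Q^{N-ps}$. A finitely supported system $t_P\ge0$, indexed by the cubes $P\subset Q$ of the tree, is a \emph{cover of $Q$} if its sum along every infinite branch starting at $Q$ is at least $1$. Let $c_Q$ be the infimum of the cost $\sum w_Pt_P^s$ over all covers. Let $\Sigma_Q$ be the sum of $c_{Q'}$ over the children $Q'$ of $Q$. Then
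\[
c_Q=\min_{0\le\alpha\le1}\big(w_Q\alpha^s+(1-\alpha)^s\Sigma_Q\big),
\]
and the minimizer $\alpha_Q$ satisfies
\begin{equation}\label{tree}
c_Q=w_Q\alpha_Q^{s-1}=(1-\alpha_Q)^{s-1}\Sigma_Q .
\end{equation}
As $\Sigma_Q\le2^{ps}w_Q$, we have $\alpha_Q\le1-c$. Put $\pi_Q=\prod_{P\supsetneq Q}(1-\alpha_P)$.

\step{Step 1.} Fix a unit cube $Q_0$ of the tree. Let $E_n=\sum c_Q\pi_Q^s$, summed over its subcubes of side $2^{-n}$. We claim that $E_n\to0$.

Let $\mu_Q=c_Q\pi_Q^{s-1}=w_Q(\alpha_Q\pi_Q)^{s-1}$. By \eqref{tree}, $\mu_Q$ is the sum of $\mu_{Q'}$ over the children of $Q$. Since $E_n=\sum\mu_Q\pi_Q$, it follows that
\[
E_n-E_{n+1}=\sum_{\ell_Q=2^{-n}}\mu_Q\pi_Q\alpha_Q=\sum_{\ell_Q=2^{-n}}w_Q(\alpha_Q\pi_Q)^s .
\]
For any cover $t$ of $Q_0$, additivity and H\"older's inequality give
\[
E_0=\mu_{Q_0}\le\sum t_P\mu_P\le\Big(\sum w_Pt_P^s\Big)^{1/s}\big(E_0-\lim E_n\big)^{1/s'} .
\]
The infimum of the cost is $c_{Q_0}=E_0$, and the claim follows.

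\step{Step 2.} We claim that $\alpha_Q^{s-1}\le C\cp((F\cap Q)/\ell_Q)$.

By scaling let $\ell_Q=1$. Let $f\in L^s$, $f\ge0$, with $If\ge1$ on $F\cap Q$. Let $m_P=\inf_P\mathcal Mf$. Let $\delta_P\ge0$ be the difference between $m_P$ and its value at the parent of $P$, with $\delta_Q=m_Q$. A branch shrinks to a point $x\in F\cap Q$, and along it
\[
1\le If(x)\le C\sum\ell_P^pm_P\le C_0\sum\ell_P^p\delta_P .
\]
By K\"onig's lemma, a finite part of the system $t_P=2C_0\ell_P^p\delta_P$ is a cover. Its cost is at most $C\sum|P|\delta_P^s\le C\int(\mathcal Mf)^s\le C\|f\|_s^s$. This proves the claim.

\step{Step 3.} We claim that $e^{-H\Psi}\le C\pi_Q^s$ on $D\cap3Q$, for a suitable $H$.

Let $x\in D\cap3Q$ and let $P\supset Q$ with $\alpha_P>0$. By Step 2 and Theorem \ref{t:est},
$U\ge c(\alpha_P\ell_P^{-p})^{\beta/p}$ on $D\cap5P$.
Let $n(P)$ be the largest integer $n$ such that $2^n$ is less than this bound. Then $\alpha_P\approx2^{n(P)p/\beta}\ell_P^p$. The cubes with $n(P)<0$ therefore contribute at most $C$ to $\sum\alpha_P$. If $n(P)=n\ge0$, then $\hat\phi_n(x)^p\ge c\alpha_P$, because $B_{\ell_P}(x)\subset5P$. For fixed $n$, the sum of these $\alpha_P$ is at most $C$ times the largest one. Thus $\sum_{P\supset Q}\alpha_P\le C(1+\Psi(x))$. Since $1-\alpha_P\ge e^{-C\alpha_P}$, the claim follows.

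\step{Step 4.} Choose $\rho$ with $D'\subset B_\rho$ and $3^q\int_{|x|>\rho}e^{-|x|}dx<\delta/2$. Cover $F\cap\bar B_{\rho+1}$ by finitely many unit cubes of the tree. For each of their subcubes $Q$ of side $2^{-n}$ in the tree, take a cover of nearly minimal cost. With $t_P$ running through all these covers, put
\[
h=\max\Big\{3\cdot\mathbf 1_{\{|x|>\rho\}},\ \max_PC_1(t_P\ell_P^{-p})^{\beta/p}\mathbf 1_{3P}\Big\}.
\]
If $C_1$ is a large constant, Lemma \ref{l:h}(i) gives $Jh>1$ on $F\cap\bar B_{\rho+1}$. Also $\phi_1>1$ outside $B_{\rho+1}$. So for some $h$-family, $\psi$ has compact support in $D$. By Step 3, the cubes $3P$ contribute to the integral at most $C\sum_Qc_Q\pi_Q^s$, up to an arbitrarily small error. By Step 1 this is less than $\delta/2$ for large $n$. For large $n$ these cubes also miss $D'$.
\end{proof}

We now prove the theorem. Fix $\e_0\in(0,1)$ and $M>1$. Put $\bar u=u+\e_0$, which is a supersolution, and $X=(U/\bar u)^{p-1}$, which is bounded by hypothesis. It suffices to show that $X\le M$. All integrals below are over $\{X>M\}$, where $U>\e_0$. For $L\ge3$ set
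\begin{gather*}
\Phi(X)=(X-M)_+^L,\qquad Z=\frac\Phi X,\qquad T=\frac{X\Phi'}\Phi-1\ge L-1,\\
\xi=\frac{\nabla U}U,\qquad\xi'=\frac{\nabla\bar u}{\bar u},\qquad\mathbf b=\A(\xi)-\A(\xi'),\qquad\mathsf d=\mathbf b\cdot(\xi-\xi')\ge0 .
\end{gather*}
Let $0\le\varphi\in W^{1,p}\cap L^\infty$ have compact support in $D$. Test the equation of $U$ with $\Phi'(X)\varphi$ and the inequality of $\bar u$ with $(X\Phi'-\Phi)\varphi$, and subtract. We have
\begin{gather*}
\Phi'=Z(1+T),\qquad X\Phi'-\Phi=XZT,\qquad X\Phi''\ge\tfrac12ZT^2,\\
\nabla X=(p-1)X(\xi-\xi'),\qquad X\bar u^q=X^{1-s'}U^q.
\end{gather*}
With $c_M=1-M^{1-s'}>0$, the result is
\begin{equation}\label{picone}
c_M\int ZTU^q\varphi+\int ZU^{p-1}\Big[\frac{p-1}2T^2\mathsf d\,\varphi+(\A(\xi)+T\mathbf b)\cdot\nabla\varphi\Big]\le0 .
\end{equation}

\step{A pointwise inequality.} Let $Y=|\xi|^p+T^2\mathsf d$ and $\iota=(2-p)_+<1$. Condition \eqref{A} has the following consequences.
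\begin{itemize}
\item If $|\xi-\xi'|<|\xi|$, then $|\mathbf b|\le C\mathsf d^{1/2}|\xi|^{(p-2)/2}$.
\item If $|\xi-\xi'|\ge|\xi|$, then $|\mathbf b||\xi|\le C\mathsf d$ and $|\mathbf b|^{p'}\le C\mathsf d$.
\item If $p\le2$, then $|\mathbf b|^{p'}\le C\mathsf d$ in all cases.
\end{itemize}
Since $T\ge1$, these imply
\[
T|\mathbf b||\xi|\le\frac{|\xi|^p}{2\Lambda}+CT^2\mathsf d,\qquad|\A(\xi)+T\mathbf b|\le CT^{\iota/p}Y^{1/p'} .
\]
Hence there is $\vartheta_0=\vartheta_0(p,\Lambda)>0$ such that, for $0<\vartheta\le\vartheta_0$ and $\mathbf e\in\R^N$,
\begin{equation}\label{point}
\frac{p-1}2T^2\mathsf d+(\A(\xi)+T\mathbf b)\cdot(\vartheta\xi+\mathbf e)\ge c\vartheta Y-CT^{\iota/p}Y^{1/p'}|\mathbf e|\ge-CT^\iota\vartheta^{1-p}|\mathbf e|^p .
\end{equation}

\step{Choice of $\varphi$.} Take the $h$-family of Lemma \ref{l:weight}, with $v=U$. Mark with a hat the quantities attached to the locally finite family $(\hat\phi_n,2^n)_{n\ge0}$. Only indices with $2^n<U$ contribute to them, so $\hat\Theta\le C$ and $\hat R\le CU^q$. Let
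\[
\varphi=\psi^k\exp\Big(-H\Psi-|x|-\e\big[\Theta+\hat\Theta+(1+U)^{-\tau}\big]\Big).
\]
By \eqref{rel}, on $\{\psi>0\}$ we have $\nabla\varphi=\varphi(\vartheta\xi+\mathbf e)$, where
\[
\vartheta=\e U\big(\omega+\hat\omega+\tau(1+U)^{-1-\tau}\big)\le C\e,\qquad|\mathbf e|\le C(g/\psi+\hat g+1).
\]
Fix $\e\in(0,1)$ so that $\vartheta\le\vartheta_0$. By \eqref{rel} and \eqref{young},
\[
\varphi\,U^{p-1}\vartheta^{1-p}|\mathbf e|^p\le C\varphi\big(\psi^{-p}R+\hat R+(1+U)^\gamma\big)\le C_{\e_0}\big(\varphi U^q+h^qe^{-H\Psi-|x|}\big).
\]
Inserting this and \eqref{point} in \eqref{picone} gives
\[
c_M\int ZTU^q\varphi\le C_{\e_0}\int ZT^\iota\big(\varphi U^q+h^qe^{-H\Psi-|x|}\big).
\]
The constant does not depend on $L$ or $h$. Since $\iota<1$ and $T\ge L-1$, we can fix $L$ so that $C_{\e_0}T^\iota\le c_MT/2$. As $X$ is bounded, so is $ZT$. Thus $\int ZTU^q\varphi\le C'\delta$ with $C'$ independent of $\delta$.

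On $D'$ we have $\psi=1$ and $\Theta=0$, so there $\varphi$ is positive and independent of $\delta$. Letting $\delta\to0$ gives $X\le M$ on $D'$, hence on $D$. Finally let $M\to1$ and $\e_0\to0$. \qed

\subsection*{Proof of Theorem \ref{t:uniq}}
\step{Sufficiency.} Assume \eqref{U}. We first show that for all $x$ and $r$ there is an $r$-admissible $\mu\in W^{-1,p'}$, carried by $E=F\cap B_{2r}(x)$, with
\begin{equation}\label{diffuse}
\|\mu\|\ge\tfrac12r^{N-ps}\cp(E/r).
\end{equation}
Condition \eqref{U} is invariant under dilations, so let $r=1$. We may assume $\cp(E)>0$. Let $\mathcal P$ be the convex set of probability measures $\nu\in W^{-1,p'}$ carried by $E$ with $I\nu\in L^{s'}$. It is nonempty by \eqref{U} and \eqref{nonpolar}. Let $a=\inf_{\mathcal P}\|I\nu\|_{s'}>0$.

By the Hahn--Banach theorem there is $f\ge0$ with $\|f\|_s=1/a$ and $\int If\,d\nu=\int fI\nu\ge1$ for all $\nu\in\mathcal P$. Let $G=B_2(x)\cap\{If<1\}$, a quasi-open set. Then $F\cap G$ carries no member of $\mathcal P$. It is therefore polar by \eqref{nonpolar}, and null by \eqref{U}. Hence $\cp(E)\le a^{-s}$. If $\nu\in\mathcal P$ nearly attains $a$, then $\mu=\|I\nu\|_{s'}^{-s}\nu$ is $1$-admissible and satisfies \eqref{diffuse}.

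Let $u$ be a large solution, extended by $\infty$ on $F$. Then $u^{(n)}=\min(u,n)$ is constant near $F$, so it is a continuous supersolution in $\R^N$. Let $x\in D$. Let $w$ be the function of Lemma \ref{l:gain}, with the above $\mu$ and $m=\inf_{B_{8r}(x)}u$; we take its $C_{1,p}$-quasi-continuous representative. For $n\ge m$, testing with $\varphi_n=\min\{1,(w-u^{(n)})_+\}$ gives
\[
\int\big(w^q-(u^{(n)})^q\big)\varphi_n\le\int\varphi_n\,d\mu\le\mu(\{w>n\})\to0 .
\]
By Fatou's lemma, $w\le u$. So $u$ satisfies \eqref{rec} for all $i\in\Z$, with $\|\nu_i\|\ge c2^{-i(N-ps)}a_i(x)$. Summing as in the proof of the lower bound gives $u\ge cW_F\ge cU_F$. By Theorem \ref{t:rigid}, $u=U_F$.

\medskip
For the converse we need a variant of Evans' theorem on polar sets.

\begin{lemma}\label{l:evans}
Let $K$ be compact and polar, and let $\delta>0$. There is a measure $\mu$ on $K$, all of whose restrictions are $1$-admissible, such that $\|\mu\|\le\delta$ and $\cp(K\cap\{\W\mu<1/\delta\})\le\delta$.
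\end{lemma}

\begin{proof}
Put
\[
P_n\mu(y)=\sum_{i=1}^n2^{iN}\int_{B_{2^{-i}}(y)}\big(2^{i(N-p)}\mu(B_{2^{-i}}(z))\big)^{\frac1{p-1}}dz,\qquad
\mathcal E_n(\mu)=\int P_n\mu\,d\mu .
\]
Then $P_n\mu\le C\W\mu\le C(\sup_nP_n\mu+\|\mu\|^{1/(p-1)})$. By Fubini's theorem, $\mathcal E_n(\mu)$ is a positive combination of the integrals $\int\mu(B_{2^{-i}}(z))^{p'}dz$. For $\e>0$, the functional
\[
\frac1{s'}\int(I\mu)^{s'}+\frac\e{p'}\mathcal E_n(\mu)-\|\mu\|
\]
is coercive and weakly lower semicontinuous on measures on $K$. Let $\mu_n$ minimize it, and put $V_n=I((I\mu_n)^{s'-1})$. Adding small multiples of capacitary measures of compact subsets of $K$ shows that $V_n+\e P_n\mu_n\ge1$ q.e.\ on $K$. Adding and subtracting restrictions of $\mu_n$ shows that equality holds $\mu_n$-a.e.

It follows that every restriction $\nu$ of $\mu_n$ satisfies $\int(I\nu)^{s'}\le\int V_n\,d\nu\le\|\nu\|$, and that
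\[
\int(I\mu_n)^{s'}+\e\mathcal E_n(\mu_n)=\|\mu_n\|\le C_K .
\]
Any weak limit point $\mu$ of $(\mu_n)$ thus has $\int\W\mu\,d\mu<\infty$. It vanishes because $K$ is polar. Hence $\|\mu_n\|\to0$. Finally $\cp(\{V_n\ge1/2\})\le2^s\|\mu_n\|$, and $\W\mu_n\ge c/\e$ q.e.\ on the rest of $K$. Take $\e$ small and then $n$ large.
\end{proof}

\step{Necessity.} Suppose that $G$ is quasi-open, $F\cap G$ is polar and $\cp(F\cap G)>0$. Since a large solution exists, $U_F$ is large and $W_F=\infty$ on $\partial D$. We construct a second large solution.

Let $\delta>0$ be small, and let $O$ be open with $\cp(O)<\delta$ and $G\cup O$ open. The set $F\cap G\setminus O=F\cap(G\cup O)\setminus O$ is an increasing union of compact polar sets $K_l$, $l\ge1$. Lemma \ref{l:evans}, applied to $K_l$ and $2^{-l}$, gives measures $\mu_l'$ with $\sum\|\mu_l'\|\le1$ such that
\begin{equation}\label{ev}
\sup_l\W\mu_l'=\infty
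\end{equation}
q.e.\ on $F\cap G\setminus O$. Enlarge $O$, keeping $\cp(O)<\delta$, so that \eqref{ev} holds at every point of $F\cap G\setminus O$.

Take $h$ with $Jh>1$ on $O$ and $\int h^q\le C\delta$. For $r\le1$, the mean of the kernel of $I$ over $B_r(z)$ is at most $C\G(z)$. So by Lemma \ref{l:h}(i), the mean of $Jh$ over $B_r(y)$ is at most $C_1\G*h^{p/\beta}(y)$. The set where this last function exceeds $1/4$ has capacity at most $C\delta$. Hence, if $\delta$ is small enough,
\[
E=F\cap G\cap\{C_1\G*h^{p/\beta}\le1/4\}
\]
has positive capacity. Choose an open ball $B$, of radius $\rho$, with $\overline{2B}\subset G\cup O$ and $\cp(E\cap B)>0$. Put $O'=O\cup(\R^N\setminus\overline{2B})$.

For each closed ball $B'\subset O'$ with rational center and radius $2^{-i-1}$, $i\ge0$, take a $2^{-i}$-admissible measure $\mu_{B'}$ on $F\cap B'$ of mass $2^{-i(N-ps)}\cp(2^i(F\cap B'))$. Apply Lemma \ref{l:lower} to the countable collection of all $\mu_l'$ and $\mu_{B'}$. Choose $\varrho_n$ so that the mollified measures $\varrho_n*\mu_{B'}$ used at stage $n$ are supported in $O'$. Let $u=\lim u_n$ be the resulting solution.

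\emph{The solution $u$ is large.} Let $y\in\partial D\cap O'$. For all large $i$, one of the balls $B'$ of radius $2^{-i-1}$ lies between $\bar B_{2^{-i-2}}(y)$ and $\bar B_{2^{-i}}(y)$. Since $W_F(y)=\infty$, \eqref{sum} gives $u_*(y)=\infty$. Now let $y\in\partial D\setminus O'$, so that $y\in F\cap G\setminus O$. Apply \eqref{sum} with $j=0$ and $\nu_i$ the restriction of $\mu_l'$ to $B_{2^{-i}}(y)$. By \eqref{ev}, again $u_*(y)=\infty$.

\emph{The solution $u$ is not $U_F$.} At stage $n$, the supports of the $\varrho_n*\mu_{B'}$ meet $\overline{2B}$ in a compact subset of $O$. Take an $h$-family with $\eta>1$ on this subset, and add the pair $(2\rho^{-1}\dist(\cdot,B),1)$. For large $n$, Lemma \ref{l:test} applies to $u_n$ with $\sigma=1$. Together with \eqref{young}, it bounds $\int\psi^ku_n^q$ independently of $n$. On $S=D\cap B\cap\{Jh\le1/2\}$ we have $\psi\ge1/2$. By Fatou's lemma,
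\[
f:=u^{p/\beta}\mathbf 1_S\in L^s .
\]

Let $y\in E\cap B$. The set $F\cap B\cap\{Jh\le1/2\}$ lies in $F\cap G$, so it has measure zero. By Chebyshev's inequality, $S$ fills at least half of every small ball centered at $y$. Suppose that $u=U_F$. Theorem \ref{t:est} gives $u\ge c2^{m\beta}a_m(y)^{1/(p-1)}$ in $D\cap B_{2^{-m}}(y)$. Therefore, for some $m_0=m_0(y)$,
\[
If(y)\ge c\sum_{m\ge m_0}a_m(y)^{s'-1}.
\]
By \eqref{kellogg}, $If=\infty$ q.e.\ on $E\cap B$. This is impossible, since $f\in L^s$ and $\cp(E\cap B)>0$. \qed

\end{document}
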